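\documentclass[reqno,11pt]{amsart}
\usepackage{amsmath,amssymb}
\allowdisplaybreaks[4]
\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\eps}{\varepsilon}
\newcommand{\pa}{\partial}
\newcommand{\La}{\Lambda}
\newcommand{\hm}{\hat m}
\newcommand{\jY}{\langle Y\rangle}
\newcommand{\cD}{\mathcal D}
\newcommand{\cB}{\mathcal B}
\newcommand{\cL}{\mathcal L}
\newcommand{\bu}{\mathbf u}
\newcommand{\bw}{\mathbf w}
\newcommand{\bW}{\mathbf W}
\newcommand{\F}{\mathbb F}
\newcommand{\np}{\nabla_{\parallel}}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\re}{Re}

\begin{document}

\title[Steady Prandtl expansion in three dimensions]{Local Validity of Prandtl Expansion for Steady Three-Dimensional Navier--Stokes Flows without Symmetry}
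\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Consider a real-analytic steady Euler flow along a curved wall in $\R^3$, and a tangentially analytic Prandtl layer beneath it which is attached at a given point. We prove that, in a neighborhood of this point independent of the viscosity $\eps$, the unforced steady Navier--Stokes equations have exact no-slip solutions that agree with the Prandtl expansion up to $O(\sqrt\eps)$ in $L^\infty$. No symmetry, monotonicity or smallness is assumed, and the velocity may turn through any angle less than $\pi$ across the layer. We carry the paired quotient and pseudo entropy of Guo and Wang over to the cross-flow: for a profile $U$ and a complex wave vector $\kappa$, we use the \textit{directional quotient} and the \textit{pseudo velocity}
\[
q=\frac{1}{\kappa\cdot U}\int_0^Y\kappa\cdot w\,dY,\qquad S=w-q\,\pa_YU .
\]
They invert the linearized equations up to frequencies of order $\eps^{-3/4}$ and give an approximate solution with error $\exp(-c\eps^{-3/4})$. The energy method takes over at the same frequency and removes this error. The values of the solution on the artificial part of the boundary are produced by the construction. We also show that every attached profile is approximated by layers to which the theorem applies.
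\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\subsection{Background}
Most boundary layers met in practice are three-dimensional. On a swept wing or on the wall of a bent duct, the pressure gradient is not aligned with the outer stream, and it drives the slow fluid near the wall sideways. This \textit{cross-flow} has no counterpart in the plane. The steady Prandtl expansion has been justified in many planar situations, and recently for axisymmetric flows \cite{GLMZ}. Apart from explicit similarity solutions, we know of no result for three-dimensional layers without symmetry. In this paper we show that every attached, tangentially analytic layer is locally the limit of exact Navier--Stokes flows.

Let $\Sigma\subset\R^3$ be a real-analytic surface and let $\mathbf x_0\in\Sigma$. On one side of $\Sigma$, near $\mathbf x_0$, we study
\begin{equation}\label{NS}
\bu\cdot\nabla\bu+\nabla p=\eps\Delta\bu,\qquad \dv\bu=0,\qquad \bu|_\Sigma=0 .
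\end{equation}

\smallskip
\noindent\textit{The outer flow and adapted coordinates:}
Let $(\bu_e,p_e)$ be a steady incompressible Euler flow that is real-analytic near $\mathbf x_0$ and tangent to $\Sigma$, with $\bu_e(\mathbf x_0)\neq0$. We call a real-analytic chart $\Phi(x,y,z)$ with $\Phi(0)=\mathbf x_0$ \textit{adapted} if
\begin{equation}\label{adapt}
\Sigma=\{y=0\},\qquad \pa_y\Phi\perp\Sigma\ \text{ on }\Sigma,\qquad \bu_e\cdot\nabla y\equiv0,
\end{equation}
and the fluid lies in $\{y>0\}$.

Any analytic coordinates $(x,z)$ on $\Sigma$, centered at $\mathbf x_0$ and with $\bu_e\cdot\nabla x>0$, extend to an adapted chart. Indeed, continue $x,z$ as constants along the normals, and let $y$ be the first integral of $\bu_e$ that equals the signed distance to $\Sigma$ on $\{x=0\}$. Since $\Sigma$ is a union of streamlines, $y$ vanishes on $\Sigma$, and $\nabla y(\mathbf x_0)$ is the unit normal.

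Let $\mathsf g=D\Phi^tD\Phi$ and
\[
J=\sqrt{\det\mathsf g},\qquad A=\mathsf g^{-1}/\mathsf g^{yy},\qquad \varrho=1/(J\mathsf g^{yy}).
\]
We represent a velocity field $\bu$ by $\bw$, where $\bu\circ\Phi=J^{-1}D\Phi\,\bw$. We write $\bw=(w,v)$, where $w=(w_1,w_2)$ consists of the $x$ and $z$ components and $v$ is the $y$ component. We also write $\np=(\pa_x,\pa_z)$ and $\dv_\parallel w=\np\cdot w$. By Appendix \ref{appA}, \eqref{NS} is equivalent to $\dv\bw=0$, $\bw|_{y=0}=0$ and
\begin{equation}\label{chart}
\begin{aligned}
\mathcal N(\bw,p)&:=\cB(\bw,\bw)+JA\nabla p-\eps\,(A:\nabla^2+\mathcal T)\bw=0,\\
\cB(\mathbf a,\mathbf b)&:=\varrho\,\mathbf a\cdot\nabla\mathbf b+Q(\mathbf a,\mathbf b).
\end{aligned}
\end{equation}
Here all derivatives are coordinate derivatives, $Q=(Q^\parallel,Q^y)$ is a symmetric bilinear map, and $\mathcal T$ is a first order operator. All coefficients are analytic.

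A subscript $0$ on a coefficient or on the Euler flow denotes its trace on $y=0$. By \eqref{adapt},
\begin{equation}\label{struct}
A^{yy}\equiv1,\qquad A_0=\begin{pmatrix}A_\parallel&0\\0&1\end{pmatrix},\qquad \bw_e=(w_e,0),\qquad \dv_\parallel w_e=0 .
\end{equation}

\smallskip
\noindent\textit{The three-dimensional Prandtl layer:}
Put
\[
Y=y/\sqrt\eps,\qquad {}'=\pa_Y,\qquad \jY=1+Y,\qquad m=Y/\jY .
\]
The Prandtl system for the tangential velocity $w_p(x,Y,z)$ is
\begin{equation}\label{Pr}
\cB_0(w_p,w_p)+\gamma=w_p'',\qquad w_p|_{Y=0}=0,\qquad w_p|_{Y=\infty}=w_{e0},
\end{equation}
where
\[
\cB_0(a,b)=\varrho_0\Big(a\cdot\np b-b'\int_0^Y\dv_\parallel a\Big)+Q_0^\parallel(a,b)
\]
and $\gamma=J_0A_\parallel\np p_{e0}=-\cB_0(w_{e0},w_{e0})$. This is the classical boundary layer system on the surface $\Sigma$. The contravariant velocity components are $w_p/J_0$, and the usual stretched distance is $(\mathsf g_{yy})_0^{1/2}\,Y$.

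Let $B_r=\{(x,z)\in\C^2:|x|<r,\ |z|<r\}$.

\begin{definition}\label{def}
A real solution $w_p$ of \eqref{Pr} is an \textit{analytic attached layer} if it is $C^3$ in $Y$, extends holomorphically in $(x,z)$ to some $B_r$, and satisfies, for some $C,c_0>0$,
\begin{align}
|w_p'|+|w_p''|+|w_p'''|&\le C\jY^{-3}&&\text{for }(x,z)\in B_r,\ Y\ge0,\label{H1}\\
w_{p,1}(0,Y,0)&\ge c_0\,m(Y)&&\text{for }Y\ge0.\label{H2}
\end{align}
\end{definition}

The coordinate $x$ is at our disposal. Hence \eqref{H2} says only that, at $\mathbf x_0$, the wall shear, the velocities inside the layer and the outer velocity all lie in one open half-plane.

The Prandtl expansion is the field $\bu_s$ represented by
\begin{equation}\label{ws}
\bw_s=(w_s,v_s)=\Big(w_e+w_p-w_{e0},\ -\sqrt\eps\int_0^Y\dv_\parallel w_p\Big).
\end{equation}
It is divergence free and vanishes on the wall. Lemma \ref{lemres} provides a pressure $p_s=p_e+O(\sqrt\eps)$ with $\mathcal N(\bw_s,p_s)=O(\sqrt\eps)$. The remainder $(\bW,p)$ must solve
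\begin{equation}\label{rem}
\begin{aligned}
&\mathcal N(\bw_s,p_s)+\cL(\bW,p)+\cB(\bW,\bW)=0,\qquad\dv\bW=0,\qquad \bW|_{y=0}=0,\\
&\cL(\bW,p):=\cB(\bw_s,\bW)+\cB(\bW,\bw_s)+JA\nabla p-\eps(A:\nabla^2+\mathcal T)\bW .
\end{aligned}
\end{equation}

There are two obstacles. The first is familiar from the planar problem: in $\cL$, the normal velocity multiplies $\pa_yw_s\sim\eps^{-1/2}$. The second is due to the cross-flow. For suitable real wave vectors, the component of $w_p$ along the wave vector changes sign inside the layer. The planar estimates rest on the positivity of this component, and its vanishing is the classical source of stationary cross-flow vortices \cite{GSW}.

\subsection{Highlights of the framework and main theorem}
Let $U=\varrho_0w_p$. For a mode $e^{sx+kz}$ we put
\begin{equation}\label{kappa}
\kappa=(s,k)\in\C^2,\qquad \La=|s|+|k|,\qquad \cD=\kappa\cdot U=sU_1+kU_2 .
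\end{equation}

\smallskip
\noindent$\bullet$ \textit{Paired directional quotient and pseudo velocity.}
For planar compressible flows, Guo and Wang \cite{GW} subtract from the temperature its background gradient times a quotient of the stream function. They choose the quotient so that the singular terms cancel exactly. We treat both tangential velocities as they treat the temperature. There is no stream function in three dimensions, so we use the flux along $\kappa$ in its place:
\begin{equation}\label{pair}
q=\frac1\cD\int_0^Y\kappa\cdot w,\qquad S=w-qU' .
\end{equation}
Then $\cD w+v\,\pa_yU=\cD S$ and $\cD q'=\kappa\cdot S$. The singular term has disappeared, and the linearized Prandtl operator reduces to two scalar equations of Airy type.

\smallskip
\noindent$\bullet$ \textit{Streamwise complex frequencies.}
On a small polydisc, analytic functions are superpositions of modes with $|k|\ll|s|$ and $|\arg s|\le2\pi/3$. So are products of two such modes, with no loss. For these modes $\cD$ is close to $sU_1$, so the cross-flow creates no critical layer.

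\smallskip
\noindent$\bullet$ \textit{Pressure estimate from the wall.}
For such frequencies the pressure need not decay away from the wall. We set it to zero on the wall and integrate the normal momentum equation. We pay for its growth by letting the polydisc shrink with the height. This works for $\La\lesssim\eps^{-3/4}$, and the remaining modes are of size $\exp(-c\eps^{-3/4})$.

\smallskip
\noindent$\bullet$ \textit{Energy estimate with polynomial damping.}
The dissipation $\eps\La^2$ beats $|\nabla\bu_s|\sim\eps^{-1/2}$ from the same frequency $\eps^{-3/4}$ on. On a box of width $L$, the linearized operator is therefore coercive once tangential polynomials of degree $O(L\eps^{-3/4})$ are damped. The damping term is analytic, so the preceding steps remove it. The cost is a factor $\exp(CL|\log L|\,\eps^{-3/4})$, which is affordable for a small fixed $L$.

\smallskip
Let $D_{L,h}=(-L,L)\times(0,h)\times(-L,L)$ and $\Omega_{L,h}=\Phi(D_{L,h})$.

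\begin{theorem}[Main Theorem]\label{main}
Let $\Phi$ be an adapted chart and let $w_p$ be an analytic attached layer. There are positive constants $L,h,c,C,\eps_0$ with the following property. For every $0<\eps\le\eps_0$, the equations \eqref{NS} have a solution $(\bu^\eps,p^\eps)$ in $\Omega_{L,h}$, smooth up to the wall, such that
\begin{equation}\label{mainest}
\|\bu^\eps-\bu_s\|_{L^\infty}+\sqrt\eps\,\|\nabla(\bu^\eps-\bu_s)\|_{L^\infty}+\|p^\eps-p_e\|_{L^\infty}\le C\sqrt\eps .
\end{equation}
On the wall, moreover, $|p^\eps-p_e|\le\exp(-c\eps^{-3/4})$.
\end{theorem}

The next theorem shows that such layers exist under every outer flow, with essentially any attached profile.

\begin{theorem}\label{layers}
Let $\Phi$ be an adapted chart. Let $\mathsf V\in C^\infty([0,\infty);\R^2)$ satisfy $\mathsf V(0)=0$, $\mathsf V=w_e(0)$ for large $Y$, and $\inf \mathsf V_1/m>0$. For every $\beta>0$ there is an analytic attached layer with $|w_p(0,Y,0)-\mathsf V(Y)|\le\beta\,m(Y)$ for all $Y\ge 0$.
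\end{theorem}

\begin{remark}
By the two theorems, near each point of the wall where it does not vanish, every real-analytic steady Euler flow is an $L^2$ limit of unforced steady no-slip Navier--Stokes flows. The gradient bound in \eqref{mainest} also justifies Prandtl's formula for the wall shear, with relative error $O(\sqrt\eps)$.
\end{remark}

\begin{remark}
Cross-flow is the typical case. By \eqref{Pr}, $w_p''=\gamma$ on the wall. The direction of $w_p$ must therefore vary with $Y$ wherever the tangential pressure gradient is not parallel to the outer velocity.
\end{remark}

\begin{remark}
Theorem \ref{main} is local. We do not prescribe the remainder on the five faces of $\Omega_{L,h}$ inside the fluid, and we claim neither uniqueness nor stability with respect to data there. The planar and axisymmetric theorems quoted below do solve boundary value problems, and they need only finite regularity. We leave open the corresponding boundary value problem in three dimensions without symmetry.
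\end{remark}

\subsection{Literature review}\mbox{}

\noindent$\bullet$ \textit{Steady planar flows.}
Guo and Nguyen \cite{GN} justified the expansion over a moving plate. For a wall at rest, Guo and Iyer \cite{GI} proved it on short intervals by means of quotient estimates. G\'erard-Varet and Maekawa \cite{GM} and Chen, Wu and Zhang \cite{CWZ} treated forced shear layers by a mode-by-mode analysis. Gao and Zhang \cite{GZ1,GZ2} allowed non-shear outer flows on short intervals, and concave layers on long ones. Iyer and Masmoudi \cite{IM} obtained global validity near the Blasius flow, and Gao and Xin \cite{GX} treated convergent channels. Guo and Wang \cite{GW} proved the expansion for the Navier--Stokes--Fourier system. Their pair of unknowns is the model for \eqref{pair}.

\noindent$\bullet$ \textit{Steady three-dimensional flows.}
The closest earlier result is due to Guo, Li, Ma and Zhang \cite{GLMZ}. They justify the expansion for axisymmetric flows with swirl in a short circular pipe, under an outer flow with constant axial velocity. Their unknowns depend on two variables and admit a stream function. For the three-dimensional Prandtl system itself, well-posedness is among the open problems listed in \cite{OS}. Shen, Wang and Yang \cite{SWY} proved that monotone planar layers are stable under three-dimensional perturbations within the steady Prandtl system.

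\noindent$\bullet$ \textit{Unsteady flows.}
Sammartino and Caflisch \cite{SC} justified the expansion for analytic data in a half-space, for a short time. Theorem \ref{main} can be viewed as a steady, spatially local counterpart. Liu, Wang and Yang \cite{LWY} showed that cross-flow makes the unsteady Prandtl system ill-posed in Sobolev spaces. Good unknowns related to $S$ appear in \cite{AWXY,MW}.

\noindent$\bullet$ \textit{Other borrowed ideas.}
Lemma \ref{airy} uses Agmon's weighted energy method \cite{Ag}. Lemma \ref{sup} combines the classical Borel--Laplace representation with balayage. Controlling low modes to gain coercivity goes back to Foias and Prodi \cite{FP}. Playing an exponential cost for low modes against a larger exponential gain recalls the method of Lebeau and Robbiano \cite{LR}.

\smallskip
\noindent\textit{Organization of the paper:}
Section \ref{sec2} contains the weights, a scalar estimate and the function spaces. Section \ref{sec3} sets up the iteration. Sections \ref{sec4} and \ref{sec5} solve the equations for a single mode, first without and then with the pressure. Section \ref{sec6} produces the exponentially accurate approximation, and Section \ref{sec7} proves Theorem \ref{main}. Appendix \ref{appA} derives \eqref{chart} and bounds the residual of \eqref{ws}. Appendix \ref{appB} proves Theorem \ref{layers}.

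\section{Preliminary: Weights, Function Spaces and Useful Estimates}\label{sec2}

\subsection{Frequencies and weights}
In Sections \ref{sec2}--\ref{sec5}, $U$ is any profile that is real for real $(x,z)$, holomorphic in $(x,z)$, zero at $Y=0$, and satisfies \eqref{H1}--\eqref{H2}. In particular $|U|\le Cm$. If $(x,z)\in B_r$ and $|k|\le2\delta|s|$, then
\[
\cD=s\,U_1(0,Y,0)\big(1+O(r+\delta)\big)
\]
uniformly in $Y$. We fix $r,\delta\in(0,\frac12]$ so small that the $O(r+\delta)$ term has modulus at most $\frac14$. We also take $r$ so small that the Euler flow, the coefficients of \eqref{chart} and $(D\Phi)^{\pm1}$, $J^{\pm1}$, $\varrho^{\pm1}$ are holomorphic near the closed polydisc of radius $r$ in $\C^3$.

We write $a\lesssim b$ or $a=O(b)$ when the constant depends only on $U$, the chart, the Euler flow, $r$ and $\delta$. Unless stated otherwise, $(x,z)\in B_r$ is a parameter. By Cauchy's inequalities, a bound on $B_r$ for a holomorphic function gives the same bound on $B_{r/2}$ for its tangential derivatives, up to a constant.

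Let $0<\ell\le\delta r/8$ be a small length, to be chosen later. The \textit{good frequencies} are
\[
G=\big\{\kappa\in\C^2:\ \re s+\delta|s|\ge\delta^{-1}|k|+\ell^{-1}\big\}.
\]
For $\kappa\in G$ we have
\begin{equation}\label{G}
|k|\le2\delta|s|,\qquad \frac1{2\ell}\le|s|\le\La\le2|s|,\qquad|\arg s|\le\frac{2\pi}3 .
\end{equation}
Since $|\arg(\cD/s)|\le\pi/12$, the number $\mu=e^{-\frac i2\arg s}$ satisfies
\begin{equation}\label{sector}
\re\mu\ge\tfrac12,\qquad \La m\lesssim\re(\mu\cD)\le|\cD|\lesssim\La m .
\end{equation}

Put $\hm=m+\La^{-1/3}$ and $\lambda=(\La\hm)^{1/2}$, so that $\La^{1/3}\le\lambda\lesssim\La^{1/2}$. We use two weights,
\begin{equation}\label{weights}
\Theta_1=e^{\nu Y}+\nu\La^{1/3}\hm^2e^{\nu Y/2}\quad(0<\nu\le c_1\La^{1/3}),\qquad \Theta_2=\hm^2\jY^{-3}.
\end{equation}
The constant $c_1\le1$ is fixed in Lemma \ref{airy}.

\begin{lemma}\label{lemw}
We have
\begin{gather}
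\int_0^Y\Theta_1\le\frac2\nu\Theta_1,\qquad
\int_0^Y\frac{\Theta_1}{\hm^2}\lesssim\min\Big\{\frac{\Theta_1}{\nu\hm^2},\ (Y+\La^{1/3})e^{\nu Y}\Big\},\label{w1}\\
\Theta_1\lesssim\La^{1/3}\hm\,e^{\nu Y},\qquad \jY\Theta_1\lesssim(Y+\La^{1/3})e^{\nu Y}.\label{w2}
\end{gather}
For $\Theta=\Theta_1$ or $\Theta_2$,
\begin{equation}\label{w3}
\jY^{-3}\int_0^Y\frac\Theta{\hm^2}\lesssim\La^{1/3}\Theta,\qquad \Theta(\tilde Y)\lesssim\Theta(Y)\ \text{ for }\tilde Y\le Y\le1 .
\end{equation}
\end{lemma}

\begin{proof}
The first bound in \eqref{w1} holds because $\hm$ is increasing. The second term of $\Theta_1$ contributes at most $2\La^{1/3}e^{\nu Y/2}$ to $\int_0^Y\Theta_1\hm^{-2}$. For the first term, $\hm^{-1}\le1+(Y+\La^{-1/3})^{-1}$ gives
\[
\int_0^Y\frac{e^{\nu\tilde Y}}{\hm^2}\,d\tilde Y\lesssim\big(\min\{Y,\nu^{-1}\}+\La^{1/3}\big)e^{\nu Y}.
\]
This proves the bound by $(Y+\La^{1/3})e^{\nu Y}$. Now use the same inequality on $(0,Y/2)$, and use $\hm\ge\hm(Y)/2$ on $(Y/2,Y)$. The integral is then bounded by a constant times
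\[
(\nu^{-1}+\La^{1/3})e^{\nu Y/2}+\frac{e^{\nu Y}}{\nu\hm^2}\lesssim\frac{\Theta_1}{\nu\hm^2}.
\]

Next, $\nu\hm\jY\le2(\nu Y+1)\lesssim e^{\nu Y/2}$. Hence $\jY(\Theta_1-e^{\nu Y})\lesssim\La^{1/3}\hm e^{\nu Y}$, which gives \eqref{w2}.

For $\Theta_1$, \eqref{w3} follows from \eqref{w1} and monotonicity. For $\Theta_2$, the first bound follows from $\int_0^Y\jY^{-3}\le m\le\La^{1/3}\hm^2$, and the second is clear.
\end{proof}

\subsection{A scalar estimate of Airy type}
Functions of $Y$ are regarded here as radial functions of $X\in\R^d$.

\begin{lemma}\label{airy}
Let $d\in\{1,2\}$, $\kappa\in G$ and $g\in L^2(\R^d)$. The equation $(\cD-\Delta)Z=g$ has a unique solution $Z\in H^1(\R^d)$. There is $c_1>0$, independent of $\kappa$ and $\ell$, such that, for $\Theta=\Theta_1$ or $\Theta_2$,
\begin{equation}\label{airyest}
|g|\le\Theta\quad\Longrightarrow\quad\lambda^2|Z|+\lambda|\nabla Z|\lesssim\Theta .
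\end{equation}
\end{lemma}

\begin{proof}
We have $m\ge\frac12\La^{-1/3}$ for $|X|\ge\La^{-1/3}$. Poincar\'e's inequality on the ball of radius $2\La^{-1/3}$ therefore gives $\La^{2/3}\int|Z|^2\lesssim\int(|\nabla Z|^2+\La m|Z|^2)$. By \eqref{sector},
\begin{equation}\label{coerc}
\int\big(\lambda^2|Z|^2+|\nabla Z|^2\big)\lesssim\re\Big(\mu\int\big(\cD|Z|^2+|\nabla Z|^2\big)\Big)\qquad\text{for all }Z\in H^1.
\end{equation}
The Lax--Milgram theorem yields existence and uniqueness.

After splitting $g$, it suffices to prove \eqref{airyest} for $\Theta=e^{\nu Y}\hm^j\jY^{-i}$ with $0\le\nu\le c_1\La^{1/3}$, $0\le j\le2$ and $0\le i\le3$. Fix $X_*\in\R^d$ and put
\[
\lambda_*=\lambda(X_*),\qquad \zeta=1+\lambda_*|X-X_*|.
\]
The functions $\hm$ and $\jY$ are $1$-Lipschitz and bounded below by $\lambda_*^{-1}$. Hence the ratio of each of them to its value at $X_*$ lies in $[\zeta^{-1},\zeta]$. For $0<\eta<1$ let
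\[
\varpi=e^{-\nu|X|}\big(1+\eta\lambda_*|X-X_*|\big)^{-10},\qquad b=\nabla\log\varpi .
\]
Since $\lambda_*\le\lambda\zeta^{1/2}$, we have $|b|\le(c_1+10\sqrt\eta)\lambda$.

Test the equation with $\mu\varpi^2\bar Z$. For $Z_1=\varpi Z$,
\[
\nabla Z\cdot\nabla(\varpi^2\bar Z)=(\nabla Z_1-bZ_1)\cdot(\nabla\bar Z_1+b\bar Z_1).
\]
We fix $c_1$ and $\eta$ so small that \eqref{coerc}, applied to $Z_1$, absorbs the terms containing $b$. Then
\[
\int\lambda^2\varpi^2|Z|^2\lesssim\int\lambda^{-2}\varpi^2\Theta^2
\lesssim\lambda_*^{-2}(\varpi\Theta)^2(X_*)\int\zeta^{11-20}\,dX\lesssim\lambda_*^{-2-d}(\varpi\Theta)^2(X_*).
\]
On the ball $|X-X_*|\le\lambda_*^{-1}$, the functions $\lambda,\varpi,\Theta$ are comparable to their values at $X_*$, and $|\cD|\lesssim\lambda_*^2$. The mean of $|Z|^2$ over this ball is thus $O(\lambda_*^{-4}\Theta(X_*)^2)$. Rescale to the unit ball. The interior $W^{2,2}$ and $W^{2,4}$ estimates for $\Delta$ now give \eqref{airyest} at $X_*$.
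\end{proof}

\subsection{Function spaces}\label{spaces}
Let $I$ be an interval of the normal variable. Let $\omega$ be a positive weight on $I$, and let $t:I\to[\ell/2,\ell]$ be continuous. Denote by $\mathcal Y$ the space of vector functions on $I$ with finite norm $\|f\|_{\mathcal Y}=\|f/\omega\|_{L^\infty}$. Denote by $\mathcal H$ the space of bounded holomorphic maps from $B'=B_{\delta\ell/8}$ to $\mathcal Y$, with the supremum norm, and by $\mathbb B$ its closed unit ball.

Define
\[
H(\kappa)=\max\{\delta|s|,\ \delta^{-1}|k|-\re s\},\qquad E_\kappa=\exp\big(sx+kz-tH(\kappa)\big).
\]
The function $H$ is subadditive, and it equals $\delta|s|$ on $G$. Also $|s|\le H/\delta$ and $|k|\le\delta(H+|s|)\le H/\delta$. Therefore
\begin{equation}\label{Ebound}
\tfrac\delta2\La\le H(\kappa)\le\delta^{-1}\La,\qquad |E_\kappa|\le e^{-\delta\ell\La/8}\ \text{ on }B'\times I .
\end{equation}

An \textit{atom} is a function $\mathsf a=E_\kappa f$ with $\kappa\in G$ and $\|f\|_{\mathcal Y}\le1$. Let $\F$ be the closed convex hull of the atoms in $\mathcal H$. By \eqref{Ebound}, $\F\subset\mathbb B$.

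\begin{lemma}[Superposition]\label{sup}
Let $a:B_{r/2}\to\mathcal Y$ be holomorphic with $\|a\|_{\mathcal Y}\le1$. Then, for all $\kappa,\tilde\kappa\in\C^2$, the functions $a$, $E_\kappa a$ and $E_\kappa E_{\tilde\kappa}a$ belong to $11\F$.
\end{lemma}

\begin{proof}
\textit{Step 1.} We show that $E_\kappa f\in e\F$ for all $\kappa\in\C^2$ and $\|f\|_{\mathcal Y}\le1$. We may assume that $\kappa=(s,k)\notin G$. Then $s$ lies in
\[
O=\{\tilde s\in\C:\ \re\tilde s+\delta|\tilde s|<\delta^{-1}|k|+\ell^{-1}\}.
\]
This is a convex region bounded by a branch of a hyperbola, and $\pa O\times\{k\}\subset G$. On $\overline O$,
\[
0\le H(\tilde s,k)-(\delta^{-1}|k|-\re\tilde s)\le\ell^{-1}.
\]
Consider $\tilde E_{\tilde s}=\exp\big(\tilde sx+kz-t(\delta^{-1}|k|-\tilde s)\big)$. For $\tilde s\in\overline O$, the ratio $\tilde E_{\tilde s}/E_{(\tilde s,k)}$ is a function on $I$ with modulus in $[1,e]$. At each point of $B'\times I$, the entire function $\tilde s\mapsto\tilde E_{\tilde s}$ is thus bounded on $\overline O$. It is therefore the Poisson integral of its boundary values. With $\mathsf m$ the harmonic measure of $O$ seen from $s$, we obtain
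\[
E_\kappa f=\int_{\pa O}\tilde E_{\tilde s}\,\frac{E_\kappa}{\tilde E_s}\,f\ d\mathsf m(\tilde s).
\]
The integrand is a continuous function of $\tilde s$ with values in $\mathcal H$, and each value is $e$ times an atom. Since $\mathsf m$ is a probability measure, the claim follows.

\textit{Step 2.} Let $d\xi$ be the uniform probability measure on the torus $|\xi_1|=|\xi_2|=r/4$. Cauchy's formula and the identity $\int_0^\infty e^{-\alpha(1-x/\xi_1)}d\alpha=\xi_1/(\xi_1-x)$ give, on $B'$,
\[
a(x,z)=\int_{\R_+^2}\int e^{-\alpha_1-\alpha_2}\,e^{\hat\kappa\cdot(x,z)}\,a(\xi)\,d\xi\,d\alpha,\qquad \hat\kappa=\Big(\frac{\alpha_1}{\xi_1},\frac{\alpha_2}{\xi_2}\Big).
\]
We have $E_\kappa e^{\hat\kappa\cdot(x,z)}=E_{\kappa+\hat\kappa}\,e^{t(H(\kappa+\hat\kappa)-H(\kappa))}$. The last factor is a function on $I$. It is bounded by $e^{\ell H(\hat\kappa)}\le e^{(\alpha_1+\alpha_2)/2}$, because $\ell\le\delta r/8$. By Step 1, $E_\kappa a\in4e\F\subset11\F$.

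Finally, $E_0=1$, and $E_\kappa E_{\tilde\kappa}/E_{\kappa+\tilde\kappa}$ is a function on $I$ with values in $(0,1]$. This gives the other two assertions.
\end{proof}

\section{Approximation and Iteration Scheme}\label{sec3}

We shall solve the linearized equations one atom at a time, up to a small error. The next lemma turns this into a solution of the nonlinear problem. Put $f^*(x,\cdot,z)=\overline{f(\bar x,\cdot,\bar z)}$, and call $f$ \textit{real} if $f^*=f$. Since $E_\kappa^*=E_{\bar\kappa}$, the set of atoms is invariant under $*$.

\begin{lemma}\label{iter}
Let $\mathsf L$ be a linear map and $\mathsf B$ a bilinear map, defined on a $*$-invariant space of functions, taking values in $\mathcal H$, and commuting with $*$. Let $R>0$ and $\tau\ge0$. Suppose that a function $W_{\mathsf a}$ is given for each atom $\mathsf a$, that $W_0=0$ and $W_{\mathsf a^*}=W_{\mathsf a}^*$, and that
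\begin{equation}\label{hyp}
\mathsf LW_{\mathsf a}-\mathsf a\in\tfrac14\F+\tau\mathbb B,\qquad \mathsf B(W_{\mathsf a},W_{\tilde{\mathsf a}})\in\tfrac1{16R}\F
\end{equation}
for all atoms $\mathsf a,\tilde{\mathsf a}$. Let $\mathbb S$ be the convex hull of the $W_{\mathsf a}$, and let $\eta>0$.
\begin{enumerate}
\item[(i)] For every real $F\in R\F$ there is a real $W\in2R\,\mathbb S$ with
\[
\|F+\mathsf LW+\mathsf B(W,W)\|_{\mathcal H}\le2R\tau+\eta .
\]
\item[(ii)] For every real $W\in2R\,\mathbb S$ and every real $F\in\F$ there is a real $V\in2\mathbb S$ with
\[
\|\mathsf LV+\mathsf B(W,V)+\mathsf B(V,W)-F\|_{\mathcal H}\le2\tau+\eta .
\]
\end{enumerate}
\end{lemma}

\begin{proof}
(i) Starting from $W^0=0$, we construct real $W^n\in2(1-2^{-n})R\,\mathbb S$ such that $F+\mathsf LW^n+\mathsf B(W^n,W^n)=F_n+e_n$, where
\[
F_n\in2^{-n}R\,\F,\qquad\|e_n\|_{\mathcal H}\le(1-2^{-n})(2R\tau+\eta/2).
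\]
Taking real parts, we may assume that $F_n$ is real. Choose a finite convex combination of atoms, symmetric under $*$, with $\|F_n+2^{-n}R\sum c_i\mathsf a_i\|_{\mathcal H}\le2^{-n-2}\eta$. Put
\[
V^n=2^{-n}R\sum c_iW_{\mathsf a_i},\qquad W^{n+1}=W^n+V^n .
\]
The new residual is $e_n+(F_n+\mathsf LV^n)+\mathsf B(W^n,V^n)+\mathsf B(V^n,W^{n+1})$. By \eqref{hyp} it lies in
\[
e_n+2^{-n}R\big(\tfrac14+\tfrac18+\tfrac18\big)\F+\big(2^{-n}R\tau+2^{-n-2}\eta\big)\mathbb B .
\]
This closes the induction. We stop when $2^{-n}R\le\eta/2$.

(ii) The operator $\tilde{\mathsf L}=\mathsf L+\mathsf B(W,\cdot)+\mathsf B(\cdot,W)$ satisfies $\tilde{\mathsf L}W_{\mathsf a}-\mathsf a\in\frac12\F+\tau\mathbb B$. Repeat the induction with $(F,\mathsf L,\mathsf B,R)$ replaced by $(-F,\tilde{\mathsf L},0,1)$.
\end{proof}

\section{Existence and Uniform Estimate for Quotient and Pseudo Velocity}\label{sec4}

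Here we solve the linearized Prandtl equation for one mode:
\begin{equation}\label{hyd}
\cD w-U'\int_0^Y\kappa\cdot w-w''=g\quad\text{on }(0,Y_*),\qquad w(0)=0 .
\end{equation}

\begin{theorem}\label{thmhyd}
Let $\ell$ be small and let $\kappa\in G$. Assume either that $\Theta=\Theta_1$ and $Y_*<\infty$, or that $\Theta=\Theta_2$ and $Y_*=\infty$. There is a linear solution operator $w=\mathcal Rg$ for \eqref{hyd}, with values in $W^{2,\infty}_{\rm loc}$, such that
\begin{equation}\label{rel}
w=S+qU',\qquad\int_0^Y\kappa\cdot w=\cD q,\qquad q(0)=0,\qquad w''=\cD S-g .
\end{equation}
If $|g|\le\Theta$, then, uniformly in $Y_*$,
\begin{equation}\label{Sq}
|S|\lesssim\frac{m\,\Theta}{\La\hm^2},\qquad|S'|\lesssim\frac\Theta\lambda,\qquad|q'|\lesssim\frac\Theta{\La\hm^2}.
\end{equation}
The operator $\mathcal R$ depends holomorphically on $(x,z)\in B_r$.
\end{theorem}

\begin{proof}
In the unknowns \eqref{pair}, equation \eqref{hyd} reads
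\[
\cD S-S''-(qU')''=g,\qquad \cD q'=\kappa\cdot S .
\]
We first replace $(qU')''$ by its principal part at the wall. Let $|g|\le\Theta$, and extend $g$ by zero beyond $Y_*$. In both cases $g(|X|)\in L^2(\R^d)$ for $d=1,2$.

\textit{Step 1. The component along $\kappa$.}
Apply Lemma \ref{airy} in $\R^2$ to the source $(\kappa\cdot g)(|X|)\cos\vartheta$, where $\vartheta$ is the polar angle. The operator commutes with rotations and reflections. By uniqueness, the solution has the form $\sigma(|X|)\cos\vartheta$. With $T=\sigma/Y$,
\begin{equation}\label{sigma}
\cD\sigma-\sigma''-T'=\kappa\cdot g,\qquad\lambda^2|\sigma|+\lambda\big(|\sigma'|+|T|\big)\lesssim\La\Theta .
\end{equation}
We have $YT'=\sigma'-T$. In particular $Y^3T'\to0$ as $Y\to0$. The equation can also be written as
\[
(Y^3T')'=Y^2(\cD\sigma-\kappa\cdot g).
\]
For $Y\le1$ we integrate this from $0$ and use \eqref{w3}. Altogether,
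\begin{equation}\label{T}
|T'|\lesssim\La\Theta,\qquad m|T'|+|T|\lesssim\La^{2/3}\Theta .
\end{equation}
These bounds near $Y=0$, together with $\sigma\cos\vartheta\in H^1(\R^2)$, show that $\sigma\in H^1_0(\R_+)$ and $T'\in L^2(\R_+)$.

\textit{Step 2. The pseudo velocity and the quotient.}
By \eqref{sector}, $|\cD'(0)|\gtrsim\La$. Let $S\in H^1_0(\R_+)$ solve
\[
\cD S-S''=g+\frac{U'(0)}{\cD'(0)}\,T' .
\]
The right side is $O(\Theta)$. Lemma \ref{airy}, applied on $\R$ to its odd extension, gives $\lambda^2|S|+\lambda|S'|\lesssim\Theta$. For $Y\le\La^{-1/3}$ we also integrate the bound on $S'$ from $0$. This proves the first two bounds in \eqref{Sq}.

By \eqref{sigma}, $\kappa\cdot S-\sigma\in H^1_0(\R_+)$ solves the homogeneous equation, so $\kappa\cdot S=\sigma$. Define
\[
q=\int_0^Y\frac\sigma\cD,\qquad w=S+qU'.
\]
The third bound in \eqref{Sq} follows from the first. Moreover $w(0)=0$ and $\kappa\cdot w=(\cD q)'$.

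\textit{Step 3. The error.}
For this $w$, the left side of \eqref{hyd} equals $\cD S-w''=g-\mathcal Eg$. With $a=Y/\cD$, so that $q'=aT$, the error is
\[
\mathcal Eg=\big(aU'-(aU')(0)\big)T'+(a'U'+2aU'')\,T+qU''' .
\]
We have $|a|\lesssim\jY/\La$. Since $|\cD-Y\cD'|=|\int_0^Y\tilde Y\cD''\,d\tilde Y|\lesssim\La m^2$, we also have $|a'|\lesssim1/\La$. Hence $|aU'-(aU')(0)|\lesssim m/\La$. By \eqref{T}, \eqref{Sq} and \eqref{w3},
\[
|\mathcal Eg|\lesssim\La^{-1}\big(m|T'|+|T|\big)+\La^{-1}\jY^{-3}\int_0^Y\frac\Theta{\hm^2}\lesssim\La^{-1/3}\Theta .
\]
Recall that $\La\ge1/(2\ell)$. For small $\ell$, the operator $\mathcal E$ has norm at most $\frac12$ for the norm $\|g/\Theta\|_{L^\infty(0,Y_*)}$. We define $\mathcal Rg$ by applying Steps 1 and 2 to $(1-\mathcal E)^{-1}g$. Then \eqref{hyd}--\eqref{Sq} hold.

The operator $\cD-\Delta:H^1\to H^{-1}$ is invertible and holomorphic in $(x,z)$. Thus every function constructed above is holomorphic with values in $L^2_{\rm loc}(0,Y_*)$. Being uniformly bounded in the stated weighted norms, these functions are holomorphic in those norms too. The Neumann series preserves this property.
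\end{proof}

\section{Existence and Uniform Estimate for Pressure}\label{sec5}

We now add the pressure and the normal momentum equation. On $0<y<h$, with $U$ and $\cD$ evaluated at $Y=y/\sqrt\eps$, consider
\begin{equation}\label{frozen}
\begin{cases}
\cD w+v\,\pa_yU-\eps\pa_y^2w+A_\parallel\kappa\,P=f_\parallel,\\
\cD v-\eps\pa_y^2v+\pa_yP=f_y,\\
\kappa\cdot w+\pa_yv=0,\qquad (w,v,P)|_{y=0}=0 .
\end{cases}
\end{equation}

\begin{theorem}\label{thmP}
There is $N_0\ge1$, independent of $\eps,\kappa,\ell,h$, with the following property. Let $\ell$ be small, $\kappa\in G$, and
\begin{equation}\label{range}
N_0\sqrt\eps\,\La\le\nu\le c_1\La^{1/3}.
\end{equation}
For every $\mathbf f=(f_\parallel,f_y)(y)$ with $|\mathbf f|\le e^{\nu Y}$, problem \eqref{frozen} has a solution $\bw=(w,v)\in W^{2,\infty}$, $P\in W^{1,\infty}$. It is linear in $\mathbf f$ and holomorphic in $(x,z)\in B_r$, and
\begin{gather}
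|\bw|+|P|\lesssim\La^{-2/3}e^{\nu Y},\qquad\sqrt\eps\,|\pa_y\bw|\lesssim\La^{-1/6}e^{\nu Y},\label{P1}\\
y\big(\La|\bw|+\eps\La|\pa_y\bw|+\La|P|+|\pa_yP|\big)\lesssim\big(h+\La^{-1/3}\big)e^{\nu Y}.\label{P2}
\end{gather}
\end{theorem}

\begin{proof}
\textit{Step 1. The velocity for a given tangential force.}
Let $|g|\le\Theta_1$ on $(0,h/\sqrt\eps)$. Put $w=\mathcal Rg$ and $v=-\sqrt\eps\,\cD q$. By \eqref{hyd} and \eqref{rel},
\[
\cD w+v\,\pa_yU-\eps\pa_y^2w=g,\qquad\kappa\cdot w+\pa_yv=0,\qquad (w,v)|_{y=0}=0 .
\]
By \eqref{Sq} and \eqref{w1},
\[
|q|\lesssim\min\Big\{\frac{\Theta_1}{\La\nu\hm^2},\ \La^{-2/3}\jY e^{\nu Y}\Big\}.
\]
Since $\sqrt\eps\La\le\nu\le\lambda$ and $\lambda\hm\ge1$, it follows that
\begin{equation}\label{wv}
\begin{gathered}
|w|\lesssim\frac{\Theta_1}{\La\hm}+\frac{\La^{-2/3}e^{\nu Y}}{\jY^2},\qquad
|w'|\lesssim\frac{\Theta_1}\lambda,\qquad|v|\lesssim\frac{\Theta_1}{\La\hm},\\
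|v'|\le\nu|w|,\qquad|v''|\le\nu|w'|\lesssim\Theta_1 .
\end{gathered}
\end{equation}

\textit{Step 2. The pressure.}
The second equation of \eqref{frozen} and the condition $P(0)=0$ force
\[
P=P[g,f_y]:=\sqrt\eps\int_0^Y(f_y-\cD v+v'').
\]
For $|g|,|f_y|\le\Theta_1$, the bounds \eqref{wv}, \eqref{w1} and \eqref{range} give
\begin{equation}\label{Pb}
|\pa_yP|\lesssim\Theta_1,\qquad\La|P|\lesssim\frac{\sqrt\eps\La}\nu\,\Theta_1\le\frac{\Theta_1}{N_0}.
\end{equation}
For $N_0$ large, the affine map $g\mapsto f_\parallel-A_\parallel\kappa\,P[g,f_y]$ is therefore a contraction for the norm $\|g/\Theta_1\|_{L^\infty}$. Its fixed point satisfies $|g|\lesssim\Theta_1$, is holomorphic in $(x,z)$, and yields a solution of \eqref{frozen}.

\textit{Step 3. The estimates.}
Inserting $\Theta_1\lesssim\La^{1/3}\hm e^{\nu Y}$ into \eqref{wv} and \eqref{Pb} gives \eqref{P1}. Next,
\[
\eps\La|\pa_y\bw|\le\nu(|w'|+|v'|)\lesssim\Theta_1,\qquad y/\hm\le\sqrt\eps\jY .
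\]
By \eqref{wv}, \eqref{Pb} and \eqref{w2}, the left side of \eqref{P2} is bounded by a constant times
\[
\sqrt\eps\jY\Theta_1+\sqrt\eps\La^{1/3}e^{\nu Y}\lesssim\big(y+\sqrt\eps\La^{1/3}\big)e^{\nu Y}.
\]
Finally, \eqref{range} implies $\sqrt\eps\La^{1/3}\le\La^{-1/3}$.
\end{proof}

\section{Existence and Uniform Estimate for Analytic Remainder}\label{sec6}

From now on $U=\varrho_0w_p$ and $0<\eps\le1$. We solve \eqref{rem}, and its linearization at the resulting flow, up to exponentially small errors.

\begin{theorem}\label{thmapp}
There are $\ell,h,c_*>0$, independent of $\eps$, such that the following holds on $B'\times(0,h)$ with $\tau=\exp(-c_*\eps^{-3/4})$.
\begin{enumerate}
\item[(i)] There is a real pair $(\bw_a,p_a)$, with $\dv\bw_a=0$ and with $\bw_a=0$, $p_a=p_e$ on $y=0$, such that
\[
|\mathcal N(\bw_a,p_a)|\lesssim\tau,\qquad|\bw_a-\bw_s|+\sqrt\eps\,|\nabla(\bw_a-\bw_s)|+|p_a-p_e|\lesssim\sqrt\eps .
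\]
\item[(ii)] Let $\cL_a$ be the linearization of $\mathcal N$ at $\bw_a$. Let $\mathbf g:B_{r/2}\to L^\infty(0,h)$ be real and holomorphic, with $|\mathbf g|\le1$. There is a real pair $(\mathbf V,p)$, with $\dv\mathbf V=0$ and $\mathbf V|_{y=0}=0$, such that
\[
|\cL_a(\mathbf V,p)-\mathbf g|\lesssim\tau,\qquad|\mathbf V|+\sqrt\eps\,|\nabla\mathbf V|\lesssim1 .
\]
\end{enumerate}
The velocities belong to $W^{2,\infty}$ and the pressures to $W^{1,\infty}$.
\end{theorem}

\begin{proof}
In Section \ref{spaces} we take
\[
N=2N_0/\delta,\qquad h=\ell/(2N),\qquad I=(0,h),\qquad\omega=1,\qquad t(y)=\ell-Ny .
\]
We shall apply Lemma \ref{iter} to the maps $\cL$ and $\cB$ of \eqref{rem}, acting on pairs $W=(\bW,p)$. By Lemmas \ref{lemres} and \ref{sup}, $\mathcal N(\bw_s,p_s)\in R\F$ with $R=C_0\sqrt\eps$, where $C_0$ does not depend on $\ell$.

Let $\theta>0$ be small, with $2N_0\theta^{2/3}\le c_1$, and put $c_*=\delta\ell\theta/8$. Let $\mathsf a=E_\kappa\mathbf f$ be an atom.

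\textit{Step 1. Definition of $W_{\mathsf a}$.}
If $\La>\theta\eps^{-3/4}$, we put $W_{\mathsf a}=0$. Then $\cL W_{\mathsf a}-\mathsf a=-\mathsf a\in\tau\mathbb B$ by \eqref{Ebound}.

Suppose now that $\La\le\theta\eps^{-3/4}$. Put
\[
\nu=\sqrt\eps\,NH(\kappa)=2N_0\sqrt\eps\,|s|,\qquad\text{so that}\qquad E_\kappa=e^{sx+kz-\ell H(\kappa)}\,e^{\nu Y}.
\]
Condition \eqref{range} holds by \eqref{G} and the choice of $\theta$. Let $(w,v,P)$ be the solution of \eqref{frozen} with force $e^{\nu Y}\mathbf f$. It depends on $(x,z)$, so we correct the divergence:
\[
v_c=-\int_0^y\dv_\parallel w\,dy,\qquad
W_{\mathsf a}=(\bW_{\mathsf a},p_{\mathsf a})=e^{sx+kz-\ell H(\kappa)}\big((w,v+v_c),\ P/J_0\big).
\]
Then $\dv\bW_{\mathsf a}=0$, and $W_{\mathsf a}=0$ on $y=0$. Each step of the construction commutes with conjugation, so $W_{\mathsf a^*}=W_{\mathsf a}^*$.

Since $\nu/\sqrt\eps\ge\La$, the bounds \eqref{P1} give, on $B_{r/2}$,
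\begin{equation}\label{vc}
(\La+y^{-1})|v_c|+|\pa_yv_c|\lesssim\La^{-2/3}e^{\nu Y},\qquad\sqrt\eps\,|\pa_y^2v_c|\lesssim\La^{-1/6}e^{\nu Y}.
\end{equation}
The same bounds hold for the tangential derivatives of $v_c$. Recall that $\La\ge1/(2\ell)$ and $\La^{1/3}\le\eps^{-1/2}$. Therefore, on $B_{r/2}$,
\begin{equation}\label{Wa}
|\bW_{\mathsf a}|+|p_{\mathsf a}|\lesssim\ell^{2/3}|E_\kappa|,\qquad|\nabla\bW_{\mathsf a}|\lesssim\eps^{-1/2}|E_\kappa| .
\end{equation}

\textit{Step 2. The linear error.}
By \eqref{struct}, \eqref{H1} and \eqref{ws}, the coefficients of $\cL$ satisfy
\begin{gather*}
\varrho w_s=U+O(y),\qquad\varrho\,\pa_yw_s=\pa_yU+O(1),\qquad\pa_yU=O(y^{-1}),\\
v_s=O(\sqrt\eps),\qquad|\np\bw_s|+|\pa_yv_s|\lesssim1,\\
J=J_0+O(y),\qquad A=A_0+O(y),\qquad A^{yy}=1 .
\end{gather*}
When $\cL$ acts on $W_{\mathsf a}$, the operator $\np$ becomes $\kappa+\np$ on the amplitudes. Subtracting \eqref{frozen}, we find that $\cL W_{\mathsf a}-\mathsf a=E_\kappa\mathbf a$, with $\mathbf a$ holomorphic on $B_{r/2}$. Moreover, $e^{\nu Y}|\mathbf a|$ is bounded by a constant times
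\begin{gather*}
|\bw|+|P|+\sqrt\eps\,|\pa_y\bw|+\eps\La^2|\bw|
+y\big(\La|\bw|+\eps\La|\pa_y\bw|+\La|P|+|\pa_yP|\big)\\
+(\La+y^{-1})|v_c|+|\pa_yv_c|+\eps|\pa_y^2v_c|,
\end{gather*}
plus the same expression for the tangential derivatives of $(\bw,P,v_c)$ of orders one and two. In the terms with $v_c$ we used $\eps\La\le1$.

By \eqref{P1}, $\eps\La^2|\bw|\lesssim\eps\La^{4/3}e^{\nu Y}\le\theta^{4/3}e^{\nu Y}$. Together with \eqref{P1}, \eqref{P2} and \eqref{vc}, this gives
\[
|\mathbf a|\lesssim\theta^{4/3}+h+\La^{-1/6}\lesssim\theta^{4/3}+\ell^{1/6}.
\]
By Lemma \ref{sup}, the first condition in \eqref{hyp} holds if $\theta$ and $\ell$ are small.

\textit{Step 3. The quadratic term.}
By \eqref{Wa}, $\cB(\bW_{\mathsf a},\bW_{\tilde{\mathsf a}})=E_\kappa E_{\tilde\kappa}\mathbf b$, where $\mathbf b$ is holomorphic on $B_{r/2}$ and $|\mathbf b|\lesssim\ell^{2/3}\eps^{-1/2}$. Since $R=C_0\sqrt\eps$, Lemma \ref{sup} gives the second condition in \eqref{hyp} if $\ell$ is small.

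We now fix $\theta$ and $\ell$. None of the smallness conditions involves $\eps$.

\textit{Step 4. Conclusion.}
Apply Lemma \ref{iter}(i) with $F=\mathcal N(\bw_s,p_s)$ and $\eta=\tau$, and put $(\bw_a,p_a)=(\bw_s,p_s)+W$. By \eqref{Wa} and \eqref{Ebound}, every $(\bW,p)\in\mathbb S$ satisfies $|\bW|+|p|+\sqrt\eps|\nabla\bW|\lesssim1$ on $B'\times I$. Together with Lemma \ref{lemres}, this proves (i). For (ii), we have $\mathbf g\in11\F$ by Lemma \ref{sup}, and we apply Lemma \ref{iter}(ii).
\end{proof}

\section{Proof of Main Theorem}\label{sec7}

Let $(\bu_a,p_a)$ be the physical flow represented by $(\bw_a,p_a)$. Let $0<L<\delta\ell/8$ be chosen below, and put $D=D_{L,h}$, $\Omega=\Omega_{L,h}$. Constants denoted by $C_L$ may depend on $L$ and $h$, but not on $\eps$. By Theorem \ref{thmapp}(i) and \eqref{M},
\[
\mathbf e:=\bu_a\cdot\nabla\bu_a+\nabla p_a-\eps\Delta\bu_a=O(\tau),\qquad|\bu_a|+\sqrt\eps\,|\nabla\bu_a|\lesssim1 .
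\]
Consider the real Hilbert spaces
\[
\mathcal X=\{\bu\in H^1(\Omega):\dv\bu=0,\ \bu|_\Sigma=0\},\qquad\mathcal V=\mathcal X\cap H^1_0(\Omega),
\]
and the bounded operator $\mathcal A:\mathcal X\to\mathcal V'$ given by
\[
\langle\mathcal A\bu,\varphi\rangle=\int_\Omega\eps\nabla\bu:\nabla\varphi+(\bu_a\cdot\nabla\bu+\bu\cdot\nabla\bu_a)\cdot\varphi .
\]

\begin{lemma}\label{right}
There is $L>0$ such that, for all small $\eps$, the operator $\mathcal A$ has a linear right inverse $\mathcal K:\mathcal V'\to\mathcal X$ with $\|\mathcal K\|\le\tau^{-1/4}$.
\end{lemma}

\begin{proof}
\textit{Step 1. The damped problem.}
Write $\hat\bu=\bu\circ\Phi$, and let $\|\cdot\|$ be the norm of $L^2(D)$. For $\bu\in\mathcal V$ the transport term integrates to zero. Hence
\[
\langle\mathcal A\bu,\bu\rangle\ge c_2\,\eps\|\nabla\hat\bu\|^2-C_2\,\eps^{-1/2}\|\hat\bu\|^2,
\]
where $c_2,C_2>0$ are independent of $L$ and $\eps$.

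Let $\Pi_n$ be the orthogonal projection of $L^2(D)$ onto the functions that are polynomials of degree at most $n$ in each of $x$ and $z$. The Legendre polynomials $\mathsf P_j$ are the eigenfunctions of $-\pa_\xi(1-\xi^2)\pa_\xi$ on $(-1,1)$, with eigenvalues $j(j+1)$. It follows that
\[
\|(1-\Pi_n)\hat\bu\|\le\frac Ln\,\|\np\hat\bu\| .
\]
Take $n=\lceil KL\eps^{-3/4}\rceil$ with $K^2=2C_2/c_2$. Then
\[
\langle\mathcal A\bu,\bu\rangle+C_2\,\eps^{-1/2}\|\Pi_n\hat\bu\|^2\ge\tfrac12c_2\,\eps\|\nabla\hat\bu\|^2\qquad\text{for }\bu\in\mathcal V .
\]
Let $F\in\mathcal V'$ have norm $1$. By the Lax--Milgram theorem there is $\bu_1\in\mathcal V$, with $\|\bu_1\|_{H^1}\le C_L\eps^{-1}$, such that
\begin{equation}\label{damp}
\mathcal A\bu_1=F-\mathbf F_1,\qquad\mathbf F_1\circ\Phi=C_2\,\eps^{-1/2}J^{-1}\Pi_n\hat\bu_1 .
\end{equation}

\textit{Step 2. The damping term is analytic.}
Write
\[
\Pi_n\hat\bu_1=\sum_{i,j\le n}\mathbf c_{ij}(y)\,\mathsf P_i(x/L)\,\mathsf P_j(z/L).
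\]
The trace inequality on the planes $y=\mathrm{const}$ gives $\sup_y|\mathbf c_{ij}|\le C_Ln\|\bu_1\|_{H^1}$. Laplace's formula
\[
\mathsf P_j(\xi)=\frac1\pi\int_0^\pi\big(\xi+\sqrt{\xi^2-1}\,\cos\vartheta\big)^j\,d\vartheta
\]
gives $|\mathsf P_j(x/L)|\le(3/L)^j$ for complex $|x|\le1$. Let $\mathbf g=\mathsf M^{-1}(\mathbf F_1\circ\Phi)$, with $\mathsf M$ as in \eqref{M}. Then $\mathbf g$ is real and holomorphic on $B_r$, and there
\[
|\mathbf g|\le C_L\,\eps^{-3/2}n^3(3/L)^{2n}\le C_L\,\eps^{-4}\exp\big(2KL\log(3/L)\,\eps^{-3/4}\big).
\]
Neither $K$ nor $c_*$ depends on $L$. We may therefore fix $L$ so small that
\[
2KL\log(3/L)\le c_*/10 .
\]
Then $|\mathbf g|\le\tau^{-1/8}$ for small $\eps$.

\textit{Step 3. Removal of the damping.}
Apply Theorem \ref{thmapp}(ii) to $\tau^{1/8}\mathbf g$ and return to physical variables. Gradients vanish as elements of $\mathcal V'$. We thus obtain $\bu_2\in\mathcal X$ with
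\[
\|\bu_2\|_{H^1}\le C_L\,\eps^{-1/2}\tau^{-1/8},\qquad\|\mathcal A\bu_2-\mathbf F_1\|_{\mathcal V'}\le C_L\,\tau^{7/8}.
\]
By \eqref{damp}, for small $\eps$,
\[
\|\mathcal A(\bu_1+\bu_2)-F\|_{\mathcal V'}\le\tfrac12,\qquad\|\bu_1+\bu_2\|_{H^1}\le\tfrac12\tau^{-1/4}.
\]
Repeat the construction for the error and sum the geometric series. This shows that $F$ has a preimage of norm at most $\tau^{-1/4}$. Hence $\mathcal A$ is onto, and we let $\mathcal K$ be the inverse of its restriction to $(\ker\mathcal A)^\perp$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Since $H^1(\Omega)\subset L^4(\Omega)$, we have $\|\bu\cdot\nabla\tilde\bu\|_{\mathcal V'}\le C_L\|\bu\|_{H^1}\|\tilde\bu\|_{H^1}$. On the ball of radius $\tau^{1/2}$ in $\mathcal X$, the map
\[
\bu\mapsto-\mathcal K(\mathbf e+\bu\cdot\nabla\bu)
\]
has size at most $C_L\tau^{3/4}$ and Lipschitz constant at most $C_L\tau^{1/4}$. For small $\eps$ it has a fixed point $\bu$ in this ball.

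The domain $\Omega$ is bounded and Lipschitz. By the de Rham--Ne\v cas theorem, an element of $H^{-1}(\Omega)$ that vanishes on $\mathcal V$ is the gradient of an $L^2$ function of comparable norm. Hence there is $p$, with $\|p\|_{L^2}\le C_L\eps^{-1/2}\tau^{1/2}$, such that
\begin{equation}\label{stokes}
-\eps\Delta\bu+\nabla p=-\mathbf e-\bu_a\cdot\nabla\bu-\bu\cdot\nabla\bu_a-\bu\cdot\nabla\bu\qquad\text{in }\Omega .
\end{equation}
Thus $(\bu^\eps,p^\eps)=(\bu_a+\bu,\ p_a+p)$ solves \eqref{NS} exactly.

It remains to bound $(\bu,p)$ pointwise. We use the local regularity theorem for the Stokes system \cite[Sections IV.4 and IV.5]{Ga}. Let $1<b<\infty$. Suppose that $(\bu,\tilde p)\in W^{1,b}\times L^b$ solves $-\Delta\bu+\nabla\tilde p=\mathbf f\in L^b$ and $\dv\bu=0$ in a domain, and that $\bu$ vanishes on a smooth open part of the boundary. Then, on every subdomain at positive distance from the rest of the boundary,
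\[
\|\bu\|_{W^{2,b}}+\|\tilde p\|_{W^{1,b}}\le C\big(\|\mathbf f\|_{L^b}+\|\bu\|_{W^{1,b}}+\|\tilde p\|_{L^b}\big),
\]
where the norms on the right are taken over the whole domain.

We apply this to \eqref{stokes}, with $\tilde p=p/\eps$, on three nested subdomains. With $b=\frac32$ we get $\bu\in W^{1,3}$, so $\bu\cdot\nabla\bu\in L^2$. With $b=2$ we get $\bu\in W^{1,6}\cap L^\infty$ and $p\in L^6$, so $\bu\cdot\nabla\bu\in L^6$. With $b=6$ we get $\bu\in C^1$ and $p\in C^0$. Each step costs only a fixed power of $\eps^{-1}$. For small $\eps$, therefore,
\[
\|\bu\|_{W^{1,\infty}(\Omega_{L/2,h/2})}+\|p\|_{L^\infty(\Omega_{L/2,h/2})}\le\tau^{1/3}.
\]
Together with Theorem \ref{thmapp}(i), this proves \eqref{mainest} on $\Omega_{L/2,h/2}$, and the bound for the wall pressure with $c=c_*/3$. Smoothness up to the wall follows by the usual bootstrap in \eqref{NS}.
\end{proof}

\appendix

\section{Reformulation in Adapted Coordinates}\label{appA}

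The contravariant components of $\bu$ are $u^i=\bw^i/J$, so $(\dv\bu)\circ\Phi=J^{-1}\dv\bw$. Those of $\bu\cdot\nabla\bu+\nabla p-\eps\Delta\bu$ are
\[
u^j\pa_ju^i+\Gamma^i_{jl}u^ju^l+\mathsf g^{ij}\pa_jp-\eps\big(\mathsf g^{jl}\pa_j\pa_lu^i+\text{terms of order at most one}\big),
\]
where $\Gamma^i_{jl}$ are the Christoffel symbols. Substitute $u^i=\bw^i/J$ and multiply by $J/\mathsf g^{yy}$. Collect the quadratic terms without derivatives in $Q$, and the lower order viscous terms in $\mathcal T$. The result is \eqref{chart}. More precisely,
\begin{equation}\label{M}
(\bu\cdot\nabla\bu+\nabla p-\eps\Delta\bu)\circ\Phi=\mathsf M\,\mathcal N(\bw,p),\qquad\mathsf M=\mathsf g^{yy}J^{-1}D\Phi .
\end{equation}

Put $w_b=w_p-w_{e0}$, and define
\[
p_b=-J_0^{-1}\int_0^YQ_0^y(2w_{e0}+w_b,w_b),\qquad p_s=p_e+\sqrt\eps\,p_b .
\]

\begin{lemma}\label{lemres}
For $(x,z)\in B_{r/2}$, $0\le y\le r$ and $0<\eps\le1$, the residual $\mathcal N(\bw_s,p_s)$ is real and holomorphic in $(x,z)$, and
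\[
|\mathcal N(\bw_s,p_s)|+|p_s-p_e|+|v_s|\lesssim\sqrt\eps .
\]
Moreover, $p_s=p_e$ on $y=0$.
\end{lemma}

\begin{proof}
By \eqref{H1}, $|w_b|\lesssim\jY^{-2}$. By \eqref{struct}, $v_s=\sqrt\eps\,v_p$ with $v_p=-\int_0^Y\dv_\parallel w_b$. Hence $v_p$ and $p_b$ are bounded, together with their tangential derivatives, and they vanish at $Y=0$.

Subtract the Euler equation $\cB(\bw_e,\bw_e)+JA\nabla p_e=0$ from $\mathcal N(\bw_s,p_s)$. Up to $O(\sqrt\eps)$, the tangential part of the difference is
\begin{gather*}
\varrho\big\{(w_e+w_b)\cdot\np w_b+w_b\cdot\np w_e+v_pw_b'\big\}\\
+\,Q^\parallel(2w_e+w_b,w_b)+J\,(A^{xy},A^{zy})\,p_b'-w_b'',
\end{gather*}
and the normal part is $Q^y(2w_e+w_b,w_b)+Jp_b'$. Every term contains a factor that is $O(\jY^{-2})$. Replacing $\varrho,Q,J,A,w_e$ by their traces on $y=0$ therefore changes these expressions by $O(y\jY^{-2})=O(\sqrt\eps)$. After this replacement, the tangential part vanishes by \eqref{Pr} and \eqref{struct}. The normal part vanishes by the definition of $p_b$.
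\end{proof}

\section{Existence of Analytic Attached Layers}\label{appB}

\begin{proof}[Proof of Theorem \ref{layers}]
We may assume that $\beta<\frac12\inf\mathsf V_1/m$.

\textit{Step 1. A first approximation.}
Let $\chi$ be a smooth cutoff, equal to $1$ on $[0,1]$ and to $0$ on $[2,\infty)$. Add to $\mathsf V$ the function
\[
\chi(Y/\eta_0)\Big(\tfrac12Y^2\big(\gamma(0)-\mathsf V''(0)\big)-\tfrac16Y^3\mathsf V'''(0)\Big).
\]
For small $\eta_0$ this changes $\mathsf V$ by at most $\frac\beta2m$. The new profile, still called $\mathsf V$, satisfies $\mathsf V''=\gamma(0)+O(Y^2)$. Put
\[
\bar w=\mathsf V+\tfrac12Y^2\chi(Y)\big(\gamma-\gamma(0)\big)+\big(1-\chi(Y)\big)\big(w_{e0}-w_{e0}(0)\big).
\]
Then $\bar w(0,Y,0)=\mathsf V$, so Sections \ref{sec2}--\ref{sec4} apply to $U=\varrho_0\bar w$. Since $\dv_\parallel w_{e0}=0$, we have $\int_0^Y\dv_\parallel\bar w=O(m^2)$.

The residual $F=\cB_0(\bar w,\bar w)+\gamma-\bar w''$ is $O(Y^2)$ near $Y=0$ and vanishes for large $Y$. In Section \ref{spaces} we now use the variable $Y$ and take
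\[
I=(0,\infty),\qquad\omega=m^2\jY^{-3},\qquad t\equiv\ell .
\]
By Lemma \ref{sup}, $F\in R\F$ with $R$ independent of $\ell$. The function $\bar w+W$ solves the equation in \eqref{Pr} if
\[
F+\mathsf LW+\cB_0(W,W)=0,\qquad\mathsf LW:=\cB_0(\bar w,W)+\cB_0(W,\bar w)-W'' .
\]

\textit{Step 2. Verification of \eqref{hyp}.}
Let $\mathsf a=E_\kappa f$ be an atom. Then $|f|\le\omega\le\Theta_2$. Put $w=\mathcal Rf$ and $W_{\mathsf a}=E_\kappa w$. By \eqref{rel} and \eqref{Sq}, $|q|\lesssim m/\La$ and
\begin{equation}\label{wB}
|w|\lesssim\La^{-1}m\jY^{-3},\qquad|w'|\lesssim\La^{-1/2}\jY^{-3},\qquad|w''|\lesssim\omega .
\end{equation}
In particular $\int_0^Y|w|\lesssim m^2/\La$. By \eqref{hyd},
\[
\mathsf LW_{\mathsf a}-\mathsf a=E_\kappa\big(\cB_0(\bar w,w)+\cB_0(w,\bar w)\big).
\]
By \eqref{wB}, the bracket is $O(\La^{-1/2}\omega)$ on $B_{r/2}$. In the same way, $\cB_0(W_{\mathsf a},W_{\tilde{\mathsf a}})=E_\kappa E_{\tilde\kappa}\,b$ with $|b|\lesssim(\La^{-1}+\tilde\La^{-1/2})\,\omega$. By Lemma \ref{sup}, \eqref{hyp} holds with $\tau=0$ once $\ell$ is small.

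\textit{Step 3. Passage to the limit.}
Apply Lemma \ref{iter}(i) with $\eta=1/j$. This gives real functions $W_j$, holomorphic on $B'$, whose residuals tend to zero. By \eqref{wB},
\[
|W_j|\lesssim\ell\,m\jY^{-3},\qquad|W_j'|+|W_j''|\lesssim\jY^{-3}.
\]
By the theorems of Montel and Ascoli, a subsequence of $(W_j,W_j')$ converges locally uniformly, with all tangential derivatives, to some $(W,W')$. The function $w_p=\bar w+W$ satisfies the boundary conditions in \eqref{Pr}, and $w_p''=\cB_0(w_p,w_p)+\gamma$.

The right side is continuous, so $w_p$ is $C^2$ in $Y$. The right side is then $C^1$ in $Y$, and its derivative is $O(\jY^{-3})$ on a smaller polydisc. This proves \eqref{H1}. For small $\ell$ we have $|W|\le\frac\beta2m$, which gives the stated approximation and \eqref{H2}.
\end{proof}

\end{document}
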